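\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\arc}{\mathcal{A}}
\newcommand{\walls}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\sys}{\operatorname{sys}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Tube geometry of fibered $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a pseudo-Anosov homeomorphism of a closed surface of genus $g$. We estimate the complex length of every short geodesic in the mapping torus of $\varphi$, using one twisting number and two distances in arc complexes. The error, measured in the hyperbolic plane, is at most $19\log g$ plus an absolute constant, and logarithmic growth is necessary. This is an effective form, for surface bundles, of the Length Bound Theorem of Brock, Canary, and Minsky.

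As consequences, we determine the systole of the mapping torus up to a factor polynomial in $g$, and we make both directions of Minsky's bounded geometry theorem effective. The proof drills out the curve and studies the resulting cusp with pleated surfaces. It does not use the model manifold.
\end{abstract}

\maketitle

\section{Introduction}

By Thurston's hyperbolization theorem and Mostow rigidity, a pseudo-Anosov homeomorphism determines a hyperbolic $3$--manifold, and hence a length for every closed curve in that manifold. The work that led to the ending lamination theorem explains which combinatorial features of the homeomorphism make a curve short. However, the constants in that work come from limiting arguments, and depend on the surface in an unknown way. Given complete knowledge of the subsurface projections of a monodromy, one cannot use those results to name a positive lower bound for the injectivity radius. This paper supplies two-sided length estimates whose dependence on the surface is explicit.

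\subsection{Short geodesics in fibered manifolds}
Throughout, $S$ is a closed, connected, oriented surface of genus $g\geq2$. A \emph{curve} is an essential simple closed curve in $S$, up to isotopy. The mapping torus of an orientation-preserving homeomorphism $\varphi$ is
\[
M_\varphi=(S\times\RR)\big/\,(x,s)\sim(\varphi(x),s+1).
\]
If $\varphi$ is pseudo-Anosov, with invariant laminations $\nu^-$ and $\nu^+$, then $M_\varphi$ is hyperbolic \cite{Th2}. A curve $\gamma$ then has a complex length
\[
\lambda(\gamma)=\ell(\gamma)+i\theta(\gamma).
\]
We ignore the direction of rotation, and take $\theta(\gamma)\in[0,\pi]$. The number $2\pi i/\lambda(\gamma)$ lies in the upper half-plane $\HH^2$. When $|\lambda(\gamma)|$ is small, it is nearly the shape of the torus bounding the Margulis tube about $\gamma$.

Minsky's bounded geometry theorem says that $\gamma$ is short if and only if $\nu^-$ and $\nu^+$ have distant projections to some subsurface bounded by $\gamma$ \cite{Mi2,Mi3}. Its sharp form is the Length Bound Theorem, which generalizes the pivot theorem for punctured tori \cite{Mi1}. For bundles it includes the following statement.

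\begin{theorem}[Minsky \cite{Mi4}, Brock--Canary--Minsky \cite{BCM}]\label{thm:bcm}
There are positive constants $\eps_S$ and $c_S$, depending only on $S$, such that for every pseudo-Anosov $\varphi$ and every curve $\gamma$ with $\ell(\gamma)<\eps_S$,
\[
d_{\HH^2}\left(\frac{2\pi i}{\lambda(\gamma)},\ \omega_M(\gamma)\right)\leq c_S.
\]
\end{theorem}

Here $\omega_M(\gamma)$ is the meridian coefficient of $\gamma$ in the model manifold, taken with nonnegative real part. Its real part measures twisting about $\gamma$, and its imaginary part counts the blocks of the model next to the tube of $\gamma$.

The proof gives no value for $c_S$. Several other entries in the dictionary between monodromy and geometry have been made effective; see Aougab's survey \cite{Ao}. In particular, Futer and Schleimer estimated the cusp of a bundle with punctured fiber \cite{FS}, and Aougab, Patel, and Taylor estimated electric distance \cite{APT}. For lengths, Viaggi gave explicit constants in the statement that a large projection forces a short curve \cite{Vi}. As far as we know, there has been no effective form of the converse, which is the direction that bounds the injectivity radius from below, or of Theorem~\ref{thm:bcm}.

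\subsection{Complex length from the arc complex}
We replace the count of blocks by distances in two arc complexes.

\begin{define}\label{def:omega}
Let $\gamma$ be a curve. Regard $Y=S-\gamma$ as a surface with one or two components, and with two punctures $p_1,p_2$, one for each side of $\gamma$. The graph $\arc(Y,p_i)$ has a vertex for each isotopy class of essential simple arc in $Y$ with at least one end at $p_i$. Disjoint arcs are joined by an edge.

Let $\nu$ be a minimal filling lamination, or a curve that crosses $\gamma$. The arcs of $\nu\cap Y$ with an end at $p_i$ form a nonempty set $\pi_i(\nu)$ of diameter at most one in $\arc(Y,p_i)$. For a pair $\nu^-,\nu^+$, let $h_i$ be the distance between $\pi_i(\nu^-)$ and $\pi_i(\nu^+)$. The \emph{height} and \emph{twist} of $\gamma$ are
\[
h=1+h_1+h_2,\qquad t=d_\gamma(\nu^-,\nu^+),
\]
where $d_\gamma$ is the annular projection distance of \cite{MM}. Finally, set
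\[
\omega(\gamma)=t+ih,\qquad Q(\gamma)=\frac{|\omega(\gamma)|^2}{\Im\omega(\gamma)}=h+\frac{t^2}{h}.
\]
\end{define}

In this paper $C$ denotes an absolute positive constant, whose value may change from one occurrence to the next. It never depends on $g$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\varphi\colon S\to S$ be pseudo-Anosov, and let $\gamma$ be a curve. If $\ell(\gamma)\leq1/(Cg^2)$, or if $Q(\gamma)\geq Cg^{21}$, then
\[
d_{\HH^2}\left(\frac{2\pi i}{\lambda(\gamma)},\ \omega(\gamma)\right)\leq19\log g+C.
\]
\end{theorem}

The coefficient $19$ is surely not the best one, but the right side must grow at least like $\log g$; see Remark~\ref{rem:sharp}. The theorem extends to all doubly degenerate surface groups without parabolics; see Remark~\ref{rem:degenerate}. We do not treat punctured fibers or geometrically finite ends.

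\begin{corollary}\label{cor:systole}
For every pseudo-Anosov $\varphi$ and every curve $\gamma$,
\[
\frac{1}{Cg^{21}\,Q(\gamma)}\ \leq\ \min\{\ell(\gamma),1\}\ \leq\ \frac{Cg^{21}}{Q(\gamma)}.
\]
The same inequalities hold with $\ell(\gamma)$ replaced by the length $\sys(M_\varphi)$ of the shortest closed geodesic, and $Q(\gamma)$ replaced by its supremum over all curves.
\end{corollary}

\subsection{Subsurface projections}
The distance formula of Masur and Schleimer \cite{MS} compares $h_i$ with a sum of large subsurface projections, with constants depending on $S$. This is the link between $\omega$ and $\omega_M$. A cruder comparison, with explicit dependence on $S$, gives an effective bounded geometry theorem.

\begin{corollary}\label{cor:projections}
Let $K\geq1$ be the largest of $1$ and the distances $d_Z(\nu^-,\nu^+)$, where $Z$ ranges over the essential subsurfaces that have $\gamma$ as a boundary component, including the annulus about $\gamma$. Then
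\[
\big(C(K+g)\big)^{-(3g-4)}\ \leq\ \min\{\ell(\gamma),1\}\ \leq\ \frac{Cg^{21}}{K}.
\]
If $d_Z(\nu^-,\nu^+)\leq K$ for all proper subsurfaces $Z$, the left side is also a lower bound for $\sys(M_\varphi)$.
\end{corollary}

The upper bound is an estimate of the kind proved in \cite{Vi}. The lower bound is the converse mentioned above.

\subsection{Drilled manifolds}
These results come from an estimate for a cusp. Let $\psi\colon S\to S$ preserve orientation, and suppose that $\gamma$ and $\psi(\gamma)$ fill $S$. Then
\[
X=M_\psi-(\gamma\times\{0\})
\]
is hyperbolic, with one cusp. The cusp has a meridian, and a longitude parallel to $\gamma$ in the fiber. Normalize the longitude to act on the upper half-space by $z\mapsto z+1$. The meridian then acts by $z\mapsto z+\tau_0$, and we call $\tau=|\Re\tau_0|+i\,|\Im\tau_0|$ the \emph{shape} of the cusp.

\begin{theorem}\label{thm:cusp}
Let $t$ and $h$ be the twist and height of $\gamma$ with respect to the pair of curves $\psi^{-1}(\gamma)$, $\psi(\gamma)$. Then
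\[
|\Re\tau-t|\leq Cgh,\qquad
\frac{\max\{1,\ h-Cg^{13}\}}{Cg^4}\leq\Im\tau\leq Cgh.
\]
\end{theorem}

\subsection{An outline of the arguments}
The method is that of Futer and Schleimer \cite{FS}, applied to the surface $Y\subset X$. It has two halves. A path in the arc complex gives a sequence of pleated surfaces, each of which advances a bounded distance along the cusp. Conversely, a sweepout gives a path of short arcs, whose horoballs occupy disjoint parts of the cusp. We collect what we need from their paper in Section~\ref{sec:pleated}, and carry out the two halves in Sections~\ref{sec:upper} and~\ref{sec:lower}. Keeping track of the real part of the cusp shape in this way is close to work of Schmalian on fractional Dehn twists \cite{Sch}.

In \cite{FS} the surface is a fiber, so the path closes up under the monodromy. Our surface $Y$ is not a fiber, and the difficulty is to anchor the two ends of the path. This is done in Section~\ref{sec:crossing}. The curve $\psi(\gamma)$ is parabolic in $X$. Its arcs in $Y$ straighten to a periodic chain of geodesics, and we examine the chain at its smallest horoball. There the two sides of $\gamma$ must come together on the cusp, and nearby the arcs must have bounded length. The second statement is an effective substitute for Thurston's efficiency of pleated surfaces \cite{Th2}, which plays the corresponding role in \cite{Mi2}; compare \cite{Vi}.

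In Section~\ref{sec:filling} we take $\psi$ to be a high power of $\varphi$ and fill the cusp, using the estimates of Hodgson--Kerckhoff and their successors. Feller, Sisto, and Viaggi have used drilling and filling in a similar way to find short curves in Heegaard splittings \cite{FSV}. Section~\ref{sec:projections} is combinatorial, and proves Corollary~\ref{cor:projections}.

\section{Pleated surfaces and the drilled cusp}\label{sec:pleated}

We begin with two facts about thin parts. The first follows by comparing the area of an embedded disk with the area of the surface.

\begin{fact}\label{fact:loop}
On a complete surface of curvature at most $-1$ and area at most $4\pi(g-1)$, every point lies on an essential loop of length at most $2\log(4g)$. Cone points of angle at least $2\pi$ are allowed.
\end{fact}

Recall that $0.1$ is a Margulis constant for orientable hyperbolic $3$--manifolds \cite{Me}. By the \emph{thin part} we mean the $0.1$--thin part. The distance from the $\eps$--thin part to the complement of the thin part is at least $\frac12\log(1/\eps)-C$. For tubes this is \cite[Theorem 1.1]{FPS1}, and for cusps it is a direct computation. Hence we may fix the following constant.

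\begin{fact}\label{fact:eps}
There is a number $\eps=1/(Cg^2)$, less than $1/(100g)$, with the following property. If a point of an orientable hyperbolic $3$--manifold lies on an essential loop of length at most $\eps$, then the ball of radius $\log(4g)+2$ about it lies in the thin part.
\end{fact}

From here to the end of Section~\ref{sec:lower}, we assume that $\gamma$ and $\psi(\gamma)$ fill $S$. We regard $Y=(S-\gamma)\times\{0\}$ as a properly embedded surface in $X$. The preimage of $\gamma\times\{0\}$ in $S\times\RR$ is the union of the curves $\psi^j(\gamma)\times\{j\}$.

Let $U$ be a thin solid torus about $\gamma\times\{0\}$. The two circles of $Y\cap\bdy U$ divide $\bdy U$ into an upper and a lower annulus. Adding one of these to $Y-U$ gives a closed surface $S_+$ or $S_-$, isotopic in $X$ to $S\times\{\pm\frac12\}$. These surfaces are incompressible in $X$, because they are so in $M_\psi$. On $S_\pm$, both $\gamma$ and $\psi^{\pm1}(\gamma)$ are isotopic into the cusp.

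\begin{lemma}\label{lem:hyperbolic}
The manifold $X$ is hyperbolic, and each component of $Y$ is quasi-Fuchsian. No essential arc of $Y$ is properly homotopic into the cusp. Two oriented essential arcs of $Y$ that are properly homotopic in $X$ are properly homotopic in $Y$.
\end{lemma}

\begin{proof}
A sphere in $X$ bounds a ball in $M_\psi$, and this ball misses $\gamma$. Put an incompressible torus in minimal position with $Y$. It is cut into annuli in $S\times[0,1]$. None of these joins the two ends, because $\gamma$ and $\psi(\gamma)$ fill. So each annulus cuts off a neighborhood of $\gamma\times\{0\}$ or of $\psi(\gamma)\times\{1\}$, and the torus is peripheral. Since $X$ has a torus end and contains $S_+$, it is not Seifert fibered. Thus $X$ is hyperbolic \cite{Th1}.

The same analysis of annuli shows that $Y$ has no accidental parabolics. Its components miss $S_+$, so they are not virtual fibers. Hence they are quasi-Fuchsian \cite{Bo}.

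For the remaining claims, lift a proper homotopy of arcs to $S\times\RR$. The ends of the arcs stay near the single curve $\gamma\times\{0\}$. Projecting to $S$ gives a homotopy through arcs with endpoints on $\gamma$. In the universal cover of $S$, an essential arc of $Y$ joins two distinct lifts of $\gamma$, and it is determined up to homotopy by this pair of lifts. Both claims follow.
\end{proof}

\subsection*{Coordinates}
Fix an auxiliary hyperbolic metric on $S$ in which $\gamma$ is geodesic. We call the lifts of $\gamma$ to $\widetilde S$ \emph{walls}, and the components of their complement \emph{regions}. Fix a wall $x_0$. Let $P_1$ and $P_2$ be the adjacent regions, on the sides of $p_1$ and $p_2$, and let $\walls_i$ be the set of walls of $P_i$ other than $x_0$. Each element of $\walls_i$ represents a homotopy class of arcs in $Y$ beginning at $p_i$.

Choose lifts of $S_+$ and $S_-$ to $\HH^3$ that agree on $P_1$. They give injections $\rho_\pm\colon\pi_1(S)\to\pi_1(X)$. For a wall $x$, let $\xi_\pm(x)\in\bdy\HH^3$ be the parabolic fixed point of the image under $\rho_\pm$ of the stabilizer of $x$. Commuting elements of $\pi_1(S)$ lie in a cyclic subgroup, so each map $\xi_\pm$ is injective.

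Normalize so that $\xi_\pm(x_0)=\infty$, and so that a generator of the stabilizer of $x_0$ acts by $z\mapsto z+1$. One lift reaches $P_2$ by passing over $\gamma$, and the other by passing under. These routes differ by the meridian. Thus, for a suitable orientation of the meridian,
\begin{equation}\label{eq:meridian}
\xi_+=\xi_-\ \text{ on }\walls_1,\qquad \xi_+=\xi_-+\tau_0\ \text{ on }\walls_2.
\end{equation}

By Shimizu's lemma, the horoball of height $1$ about $\infty$ and its translates have disjoint interiors. We call these \emph{the horoballs}. Their quotient is a cusp neighborhood with longitude of length $1$ and boundary of area $\Im\tau$. The \emph{length} of an essential arc of $Y$ is the distance between the horoballs at the two ends of a lift. Recall that horoballs with centers $z,z'$ and Euclidean diameters $d,d'$ lie at distance
\begin{equation}\label{eq:horoballs}
2\log\big(|z-z'|/\sqrt{dd'}\,\big).
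\end{equation}

\subsection*{Pleated surfaces}
Every ideal triangulation of $Y$ is realized by a pleated map $f\colon Y\to X$. This map is $1$--Lipschitz for the induced hyperbolic metric, and it takes each edge to a geodesic. Consider the lift of $f$ corresponding to $P_i$ under $\rho_+$. The edges that run to $\infty$ are vertical lines over certain points $\xi_+(x)$, with $x\in\walls_i$. Joining these points in order gives a polygonal line $L_i\subset\mathbb C$, invariant under $z\mapsto z+1$.

\begin{lemma}\label{lem:pleated}
The puncture $p_i$ has an embedded horocyclic neighborhood in $Y$ whose boundary crosses each edge where that edge enters its horoball. The length of this boundary equals the length of one period of $L_i$, and lies between $1$ and $12g$.

Furthermore, every nonzero element of $\ZZ+\ZZ\tau_0$ has absolute value at least $1/(12g)$, and $\Im\tau\geq1/(200g^2)$.
\end{lemma}

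\begin{proof}
The neighborhood is constructed in \cite[Lemmas 2.5 and 2.6]{FS}, for any embedded cusp neighborhood of $X$. Its boundary is at least as long as the longitude. By \cite[Lemma 3.6]{FS}, it has length at most $6|\chi(Y)|\leq12g$.

Now apply this to the maximal cusp of $X$. There the longitude has length at most $12g$, while every slope has length at least $1$, so that the area is at least $\sqrt3/2$. Rescaling gives the last two claims.
\end{proof}

\section{Parabolic curves that cross $\gamma$}\label{sec:crossing}

In this section, $(\beta,\rho,\xi)$ denotes either $(\psi(\gamma),\rho_+,\xi_+)$ or $(\psi^{-1}(\gamma),\rho_-,\xi_-)$. In both cases $\beta$ crosses $\gamma$ and $\rho(\beta)$ is parabolic. The following proposition anchors the paths used in the next two sections.

\begin{prop}\label{prop:crossing}
The curve $\beta$ has the following properties.
\begin{enumerate}
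\item Some lift of $\beta$ crosses three consecutive walls $x_1,x_0,x_2$, with $x_i\in\walls_i$, such that $|\xi(x_1)-\xi(x_2)|\leq2$.
\item For $i=1,2$, some arc of $\pi_i(\beta)$ has length at most $Cg^{10}$.
\end{enumerate}
\end{prop}

We set up notation for the proof. Fix a lift of $\beta$, and let $y_j$, for $j\in\ZZ$, be the walls that it crosses, in order. The stabilizer of this lift has a parabolic fixed point $q$. Since that stabilizer commutes with no wall stabilizer, $q\neq\xi(y_j)$ for all $j$. For the rest of this section, change coordinates so that $q=\infty$. Define
\[
z_j=\xi(y_j),\qquad r_j=|z_j-z_{j+1}|,
\]
and let $d_j$ be the Euclidean diameter of the horoball at $z_j$. Let $e_j$ be the geodesic from $z_j$ to $z_{j+1}$. It is a lift of the geodesic representing an arc of $\beta\cap Y$.

Let $G_j$ be the image under $\rho$ of the stabilizer of the region between $y_j$ and $y_{j+1}$. An element that preserves two regions preserves every wall between them. Therefore $G_{j-1}\cap G_j$ is a cyclic parabolic group fixing $z_j$, and $G_{j-1}\cap G_{j+1}$ is trivial.

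The next lemma says that two of the geodesics $e_j$ cannot stay together for long.

\begin{lemma}\label{lem:fellow}
There is a number $\Lambda\geq1$, with $\log\Lambda\leq Cg^{10}$, such that for every $j$,
\begin{align}
\min\{r_{j-1},r_j\}&\leq\Lambda\,d_j,\label{eq:adjacent}\\
\min\{r_{j-1},r_{j+1}\}&\leq\Lambda\max\{r_j,d_j,d_{j+1}\}.\label{eq:skip}
\end{align}
\end{lemma}

\begin{proof}
We prove both inequalities at once. Put $e=e_{j-1}$ and $G=G_{j-1}$. For \eqref{eq:adjacent}, put $e'=e_j$, $G'=G_j$, and $z'=z_j$; we call this the \emph{adjacent case}. For \eqref{eq:skip}, put $e'=e_{j+1}$, $G'=G_{j+1}$, and $z'=z_{j+1}$. Write the desired inequality as $r\leq\Lambda\delta$. Then $e$ and $e'$ are semicircles of diameter at least $r$, with endpoints $z_j$ and $z'$ at most $\delta$ apart.

Let $\eta=\eps/5$ and $\kappa=5/\eta$. For each integer $k\geq0$ such that $v_k=\kappa\delta\exp(k)$ is at most $r/\kappa$, let $w_k\in e$ and $w_k'\in e'$ be the points at Euclidean height $v_k$ on the halves that end at $z_j$ and $z'$. Each is displaced horizontally from its endpoint by at most $2v_k^2/r$. Hence
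\[
d(w_k,w_k')\leq\frac{\delta}{v_k}+\frac{4v_k}{r}\leq\eta.
\]
For $k\neq m$ we have $d(w_k,w_m)\geq1$. All of these points lie above the horoball at $z_j$. It suffices to show that there are at most $Cg^{10}$ values of $k$, since then $\log(r/\delta)\leq Cg^{10}+2\log\kappa$.

Extend the arcs of $\beta\cap Y$ to an ideal triangulation, and let $f\colon Y\to X$ be the pleated map. Then $e$ and $e'$ are pleating lines of lifts of $f$ that are equivariant under $G$ and $G'$, respectively.

\smallskip
\emph{Step 1: no nontrivial element of $\pi_1(X)$ moves $w_k$ or $w_k'$ by at most $\eps$.}
Suppose that some element does. By Fact~\ref{fact:loop}, the points of $Y$ corresponding to $w_k$ and $w_k'$ lie on essential loops of length at most $2\log(4g)$. By Fact~\ref{fact:eps}, the images of both loops lie in one component of the thin part of $X$. They give nontrivial elements $u\in G$ and $u'\in G'$ that preserve the same lift of this component, and so commute.

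Both elements lie in the surface group $\rho(\pi_1S)$, so they have a common nontrivial power. Thus we are in the adjacent case, and the lifted component is a horoball centered at $z_j$. The element with small displacement is then a parabolic fixing $z_j$. But $w_k$ and $w_k'$ lie outside the horoball at $z_j$. By Lemma~\ref{lem:pleated}, such a parabolic moves them by at least $2\operatorname{arcsinh}(1/(24g))>\eps$. This is a contradiction.

\smallskip
\emph{Step 2: counting.}
The map $f$ is $1$--Lipschitz and $\pi_1$--injective. By Step~1, the points of $Y$ corresponding to $w_k$ and $w_k'$ have injectivity radius at least $\eps/2$. The set of all such points of $Y$ can be covered by at most $Cg/\eta^2\leq Cg^5$ sets of diameter at most $\eta$. Assign to $k$ a pair of these sets, one containing each of its two points.

Suppose that $k\neq m$ are assigned the same pair. Then there are $u\in G$ and $u'\in G'$ with
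\[
d(uw_k,w_m)\leq\eta,\qquad d(u'w_k',w_m')\leq\eta.
\]
So $u^{-1}u'$ moves $w_k$ by at most $4\eta<\eps$. By Step~1, $u=u'\in G\cap G'$. Therefore $u$ is trivial, or a parabolic fixing $z_j$. In either case $u$ preserves the horospheres about $z_j$. But $w_k$ and $w_m$ lie at distance at least $1$ along a geodesic that ends at $z_j$. Hence $d(uw_k,w_m)\geq1$, a contradiction. It follows that there are at most $Cg^{10}$ values of $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crossing}]
The element $\rho(\beta)$ acts as a Euclidean translation that shifts the indices. So the sequence $d_j$ is periodic, and we may renumber it so that $d_0$ is smallest. The horoballs have disjoint interiors, so \eqref{eq:horoballs} gives
\begin{equation}\label{eq:disjoint}
r_j^2\geq d_jd_{j+1}\geq d_0^2.
\end{equation}

Consider the horosphere about $z_0$. Inverting in the unit sphere centered at $z_0$ shows that $e_0$ crosses this horosphere at intrinsic distance $d_0/r_0\leq1$ from its highest point. The same holds for $e_{-1}$. So the two crossing points are at most $2$ apart. Now apply an element of $\pi_1(S)$ that takes $y_0$ to $x_0$, and return to the coordinates of Section~\ref{sec:pleated}. The walls $y_{\pm1}$ become walls $x_1\in\walls_1$ and $x_2\in\walls_2$, in some order. The two crossing points become the points at height $1$ over $\xi(x_1)$ and $\xi(x_2)$. This proves (1).

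For (2), we use \eqref{eq:adjacent} at $j=0$. After reversing the indices if necessary, $r_0\leq\Lambda d_0$. Then \eqref{eq:disjoint} gives $d_1\leq\Lambda^2d_0$, and \eqref{eq:skip} gives
\[
\min\{r_{-1},r_1\}\leq\Lambda^3d_0.
\]
By \eqref{eq:horoballs}, the arc covered by $e_j$ has length at most $2\log(r_j/d_0)$. So there are two consecutive arcs of $\beta\cap Y$, each of length at most $6\log\Lambda$. They arrive at their common point of $\gamma$ from opposite sides. Thus one has an end at $p_1$, and the other has an end at $p_2$.
\end{proof}

\section{Upper bound: drilled manifolds}\label{sec:upper}

In this section we prove the two upper bounds of Theorem~\ref{thm:cusp}. The plan is to write the meridian as a sum of four pieces: one over $\gamma$, one under $\gamma$, and one along each side.

Identify the wall $x_0$ with $\RR$, so that the chosen generator of its stabilizer acts by adding $1$. The walls in $\walls_i$ project orthogonally to intervals of $x_0$ with disjoint interiors. Each interval has length at most $1$, and their order is the order in which the corresponding arcs leave $p_i$. Let $s(x)$ be the midpoint of the interval of $x$, and define
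\[
u(x)=\xi_+(x)-s(x)\in\mathbb C.
\]
This function on $\walls_1\cup\walls_2$ is invariant under the stabilizer of $x_0$.

\begin{lemma}\label{lem:lipschitz}
If $x,x'\in\walls_i$ represent simple arcs at distance $d$ in $\arc(Y,p_i)$, then $|u(x)-u(x')|\leq13g(d+1)$.
\end{lemma}

\begin{proof}
Suppose first that the arcs are disjoint, or equal up to orientation. Pleat $Y$ along an ideal triangulation that contains both. By invariance, we may assume that $s(x)\leq s(x')<s(x)+1$. Then $\xi_+(x)$ and $\xi_+(x')$ lie on a single period of the polygonal line $L_i$. By Lemma~\ref{lem:pleated}, they are at most $12g$ apart. So $|u(x)-u(x')|\leq12g+1\leq13g$. In general, sum this estimate along a geodesic of $\arc(Y,p_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}, upper bounds]
Let $x_1^\pm,x_2^\pm$ be the walls given by Proposition~\ref{prop:crossing}(1) for $\beta=\psi^{\pm1}(\gamma)$. Put
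\[
E^\pm=\xi_\pm(x_2^\pm)-\xi_\pm(x_1^\pm),\qquad T^\pm=s(x_2^\pm)-s(x_1^\pm).
\]
Then $|E^\pm|\leq2$. The endpoints of the lift of $\psi^{\pm1}(\gamma)$ project into the intervals of $x_1^\pm$ and $x_2^\pm$. Hence $|T^+-T^-|$ is, up to an absolute error, the number of intersections of the two lifts in the annular cover for $\gamma$. That is,
\begin{equation}\label{eq:twist}
\big|\,|T^+-T^-|-t\,\big|\leq C.
\end{equation}

By \eqref{eq:meridian} and the definition of $u$,
\[
E^+=u(x_2^+)-u(x_1^+)+T^+,\qquad E^-=u(x_2^-)-u(x_1^-)+T^--\tau_0.
\]
Subtracting, we find
\[
\tau_0-(T^--T^+)=\big[u(x_2^-)-u(x_2^+)\big]-\big[u(x_1^-)-u(x_1^+)\big]+E^+-E^-.
\]
The wall $x_i^\pm$ represents an arc of $\pi_i(\psi^{\pm1}(\gamma))$. So $x_i^+$ and $x_i^-$ represent arcs at distance at most $h_i+2$. By Lemma~\ref{lem:lipschitz},
\[
\big|\tau_0-(T^--T^+)\big|\leq13g(h_1+h_2+6)+4\leq Cgh.
\]
Since $T^--T^+$ is real, this and \eqref{eq:twist} give $\Im\tau\leq Cgh$ and $|\Re\tau-t|\leq Cgh$.
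\end{proof}

\section{Lower bound: drilled manifolds}\label{sec:lower}

Fix $i\in\{1,2\}$, and let $Y_i$ be the component of $Y$ containing $p_i$. Let $f^\pm\colon Y_i\to X$ be pleated along an ideal triangulation that contains the arcs of $\psi^{\pm1}(\gamma)\cap Y_i$. We will sweep from $f^-$ to $f^+$ and follow the shortest arcs. First we locate these arcs at the two ends of the sweepout.

\begin{lemma}\label{lem:ends}
Let $b$ be a shortest arc from $p_i$ to $p_i$ in the metric induced by $f^\pm$. Then $b$ lies within distance $Cg^{13}$ of $\pi_i(\psi^{\pm1}(\gamma))$ in $\arc(Y,p_i)$.
\end{lemma}

\begin{proof}
Let $a\in\pi_i(\psi^{\pm1}(\gamma))$ be the arc of Proposition~\ref{prop:crossing}(2). It is a pleating line of $f^\pm$. Remove from $Y_i$ the cusp neighborhoods with boundary length $1$. Simple geodesics meet these only in rays that run straight out the cusp. So all intersections of $a$ and $b$ lie in the compact parts $a_0$ and $b_0$ that remain.

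By Lemma~\ref{lem:pleated}, the length of $a_0$ is at most $Cg^{10}+2\log(12g)$. By \cite[Lemma 3.8]{FS}, the length of $b_0$ is at most $2\log(12g)$. Thus $b_0$ stays within distance $\log(12g)$ of the horocycle of length $1$ about $p_i$. The injectivity radius is bounded below on this horocycle, and it decays at most exponentially with distance. So it is at least $1/(Cg)$ along $b_0$.

Cut $a_0$ and $b_0$ into segments of length about one quarter of this lower bound. A segment of $a_0$ meets a segment of $b_0$ at most once. Hence
\[
i(a,b)\leq C\cdot g^{11}\cdot g\log g\leq Cg^{13}.
\]
Finally, the distance from $a$ to $b$ is at most $i(a,b)+1$. Indeed, follow $b$ from $p_i$ to its first intersection with $a$, and continue along $a$. This gives an essential arc with an end at $p_i$, which is disjoint from $a$ and meets $b$ fewer times than $a$ does.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}, lower bound]
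By Lemma~\ref{lem:hyperbolic}, the cover of $X$ associated to $Y_i$ is quasi-Fuchsian. We use the following results of \cite{FS} in this cover.

There is a continuous family $f_s\colon Y_i\to X$, for $s\in[0,1]$, from $f^-$ to $f^+$. Each $f_s$ induces a hyperbolic metric with at most one cone point, of angle in $[2\pi,4\pi)$ \cite[Proposition 6.4]{FS}. Call an arc from $p_i$ to $p_i$ \emph{short at time $s$} if it is shortest in this metric among all such essential arcs. Arcs that are short at the same time are simple and disjoint, up to homotopy \cite[Lemma 3.3]{FS}. The surface has a cusp neighborhood of area at least $1$ that maps into the horoballs \cite[Lemma 6.5]{FS}. Therefore a short arc has length at most $2\log(2\pi|\chi(Y_i)|)\leq2\log(4\pi g)$ in $X$ \cite[Lemma 3.8]{FS}.

Lift each arc that is ever short so that it begins at $\infty$. The horoball at its other end has diameter at least $(4\pi g)^{-2}$. By Lemma~\ref{lem:hyperbolic}, distinct arcs give horoballs in distinct orbits of $\ZZ+\ZZ\tau_0$. Shrink all of these horoballs to diameter exactly $(4\pi g)^{-2}$. Their vertical shadows then have disjoint interiors, and project to disjoint disks in the cusp torus. So the number $n\geq1$ of arcs that are ever short satisfies
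\begin{equation}\label{eq:packing}
n\leq Cg^4\,\Im\tau.
\end{equation}

The set of times at which a given arc is short is closed. These $n$ closed sets cover $[0,1]$, and when two of them meet, the corresponding arcs are disjoint. Hence the $n$ arcs span a connected subgraph of $\arc(Y,p_i)$. It contains the shortest arcs of both $f^-$ and $f^+$. By Lemma~\ref{lem:ends},
\[
h_i\leq n+Cg^{13}.
\]
Combining this with \eqref{eq:packing}, for $i=1$ and $i=2$, gives the lower bound on $\Im\tau$.
\end{proof}

\begin{corollary}\label{cor:shape}
In the setting of Theorem~\ref{thm:cusp}, $d_{\HH^2}(\tau,\,t+ih)\leq19\log g+C$.
\end{corollary}

\begin{proof}
The theorem gives $h/(Cg^{17})\leq\Im\tau\leq Cgh$. Travel from $t+ih$ to $t+igh$, then to $\Re\tau+igh$, and then to $\tau$. The three steps have lengths at most $\log g$, $C$, and $18\log g+C$.
\end{proof}

\section{Filling the cusp}\label{sec:filling}

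To pass from cusps to tubes, we use the following consequences of the cone deformation theory of Hodgson and Kerckhoff \cite{HK}. Part (1) is contained in \cite[Corollary 6.13]{FPS2}. Part (2) is contained in \cite{HK} and \cite[Theorem 1.2]{Mag}.

\begin{theorem}\label{thm:filling}
There are absolute constants $L_0$ and $C$ such that the following holds. Let $X$ be a finite-volume hyperbolic $3$--manifold with one cusp, of shape $\tau$ with respect to a meridian and longitude. Let $L^2=|\tau|^2/\Im\tau$, and let $M$ be the Dehn filling along the meridian.
\begin{enumerate}
\item If $M$ is hyperbolic, and the core of the filling is a geodesic of length $\ell\leq0.09$, then $L^2\geq2\pi/\ell-17$.
\item If $L\geq L_0$ and $|\tau|\geq3$, then $M$ is hyperbolic, the core is isotopic to a geodesic, and its complex length satisfies $|\lambda-2\pi i/\tau|\leq C/L^4$.
\end{enumerate}
\end{theorem}

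The real part of $2\pi i/\tau$ is $2\pi/L^2$, and $z\mapsto2\pi i/z$ is an isometry from the right half-plane to $\HH^2$. After increasing $L_0$, the estimate in (2) therefore gives
\begin{equation}\label{eq:filled}
d_{\HH^2}(2\pi i/\lambda,\ \tau)\leq1.
\end{equation}

We also need Otal's theorem that short geodesics are unknotted \cite{Ot}. We include a proof in order to record the constant. Let $N\cong S\times\RR$ be the infinite cyclic cover of $M_\varphi$.

\begin{lemma}\label{lem:otal}
A primitive closed geodesic in $M_\varphi$ of length at most $\eps$ lifts to a closed geodesic in $N$. The lift is isotopic in $N$ to a simple curve in a level surface.
\end{lemma}

\begin{proof}
Call the geodesic $c$. A simplicial hyperbolic surface homotopic to the fiber satisfies Fact~\ref{fact:loop}. By Fact~\ref{fact:eps}, if such a surface comes within distance $1$ of $c$, then it contains an essential loop that maps into the Margulis tube of $c$. If $c$ had nonzero algebraic intersection with the fiber, it would meet the surface, and a power of $c$ would lie in $\pi_1(S)$. This is absurd, so $c$ lifts to $N$.

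Denote the lift by $c$ again, and its tube by $T$. Choose $W=S\times[-k,k]$ containing $T$ in its interior. There is a continuous family of simplicial hyperbolic surfaces that begins above $W$ and ends below $W$ \cite[Sections 4--5]{Ca}. Some surface of the family meets $c$. Stop at the first surface that comes within distance $1$ of $c$. It contains an essential loop that maps into $T-c$. The track of this loop, up to that time, misses $c$. It yields a $\pi_1$--injective singular annulus in $W-\operatorname{int}T$ that joins $\bdy T$ to $S\times\{k\}$.

By the annulus theorem \cite{CF}, an embedded essential annulus joins the same two boundary components. Its end on $S\times\{k\}$ is an essential simple curve, homotopic to a power of $c$. A simple curve is not a proper power, so the other end is a longitude of $T$. The annulus therefore gives the desired isotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
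Let $\psi=\varphi^n$, with $n$ large. Then $M_\psi$ covers $M_\varphi$, and $\gamma$ has the same complex length in both. The curves $\gamma$ and $\psi(\gamma)$ fill $S$. After labeling the laminations suitably, every Hausdorff limit of the curves $\varphi^{\pm n}(\gamma)$ contains $\nu^\pm$. So for large $n$ we have $\pi_i(\nu^\pm)\subset\pi_i(\psi^{\pm1}(\gamma))$, and the annular projections of $\nu^\pm$ and $\psi^{\pm1}(\gamma)$ are a bounded distance apart. Thus the twist and height in Theorem~\ref{thm:cusp} differ from those of $\nu^-,\nu^+$ by at most an absolute constant. By Corollary~\ref{cor:shape}, the shape $\tau$ of the cusp of $X=M_\psi-(\gamma\times\{0\})$ satisfies
\begin{equation}\label{eq:tau-omega}
d_{\HH^2}(\tau,\omega(\gamma))\leq19\log g+C.
\end{equation}

Let $C_1$ be an absolute constant, to be chosen below. We claim that either hypothesis of the theorem, with a large enough constant, implies $L^2\geq C_1g^2$.

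Suppose that $\ell(\gamma)\leq1/(Cg^2)$. The isotopy of Lemma~\ref{lem:otal} takes place in a compact subset of $N$, which embeds in $M_\psi$ when $n$ is large. So $X$ is the complement of the geodesic representative of $\gamma$, and the claim follows from Theorem~\ref{thm:filling}(1).

Suppose instead that $Q(\gamma)\geq Cg^{21}$. The function $\log(|z|^2/\Im z)$ is a Busemann function on $\HH^2$, and so is $1$--Lipschitz. By \eqref{eq:tau-omega}, the ratio $Q(\gamma)/L^2$ is at most an absolute multiple of $g^{19}$. The claim follows again.

By Lemma~\ref{lem:pleated}, we now have $|\tau|^2=L^2\Im\tau\geq C_1/200$. Choose $C_1$ so that Theorem~\ref{thm:filling}(2) applies. The filled manifold is $M_\psi$, and the core is $\gamma$. The theorem follows from \eqref{eq:filled} and \eqref{eq:tau-omega}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:systole}]
At $z=2\pi i/\lambda(\gamma)$, the function $|z|^2/\Im z$ takes the value $2\pi/\ell(\gamma)$. So if Theorem~\ref{thm:main} applies to $\gamma$, then $\ell(\gamma)Q(\gamma)$ lies between $1/(Cg^{19})$ and $Cg^{19}$. If it does not apply, then $\ell(\gamma)>1/(Cg^2)$ and $1\leq Q(\gamma)<Cg^{21}$. In both cases the stated inequalities hold.

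The upper bound for the systole follows at once. For the lower bound, Lemma~\ref{lem:otal} shows that either $\sys(M_\varphi)>\eps$, or $\sys(M_\varphi)=\ell(\gamma)$ for some curve $\gamma$.
\end{proof}

\begin{remark}\label{rem:sharp}
The error in Theorem~\ref{thm:main} cannot be less than $\log g-C$. To see this, fix a nonseparating curve $\gamma$ in genus two, and a map $\psi$ such that $\gamma$ and $\psi(\gamma)$ fill. Let $\varphi_k$ be the composition of $\psi$ with the $k$th power of the Dehn twist about $\gamma$. This does not change $X$, but it replaces $\tau_0$ by $\tau_0\pm k$. By Theorem~\ref{thm:filling}, the map $\varphi_k$ is pseudo-Anosov for large $k$. Moreover $\lambda(\gamma)\to0$, while $\Im(2\pi i/\lambda(\gamma))$ stays bounded.

Now take a cyclic cover of degree $g-1$ in which $\gamma$ has connected preimage $\widehat\gamma$. It has genus $g$, and a power of $\varphi_k$ lifts to it. For large $k$, we have $\lambda(\widehat\gamma)=(g-1)\lambda(\gamma)$. Hence $\Im(2\pi i/\lambda(\widehat\gamma))\leq C/g$, whereas $\Im\omega(\widehat\gamma)\geq1$.
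\end{remark}

\begin{remark}\label{rem:degenerate}
Theorem~\ref{thm:main} also holds for a doubly degenerate manifold $N\cong S\times\RR$ without parabolics, where $\nu^\pm$ are the ending laminations. Indeed, the pairs of invariant laminations of pseudo-Anosov maps are dense among pairs of ending laminations. Doubly degenerate groups vary continuously with their ending laminations \cite[Section 6]{LS}. So along an approximating sequence the complex length of $\gamma$ converges, and its twist and height eventually agree with those of $\nu^-,\nu^+$ up to an absolute error. This extension relies on the ending lamination theorem, but on none of its constants.
\end{remark}

\section{Subsurface projections and the arc complex}\label{sec:projections}

It remains to compare heights with subsurface projections. In this section we regard the boundary components of a subsurface as punctures. The complexity of a surface $Z$ is $\zeta(Z)=3\operatorname{genus}(Z)-3+\#\{\text{punctures}\}$.

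We use two facts from \cite{MM}. First, any two curves in a surface of complexity at least two are joined by a tight geodesic of multicurves. In such a geodesic, the multicurves that miss a given subsurface are consecutive \cite[Lemmas 4.5 and 4.10]{MM}. Second, a geodesic all of whose vertices cut a proper subsurface has a projection of bounded diameter to that subsurface. Webb showed that the bound is absolute \cite{We}.

\begin{lemma}\label{lem:arc-bound}
Let $Z$ be a connected surface of complexity $\zeta\geq1$, with a puncture $p$. Let $a,b\in\arc(Z,p)$ and $K\geq1$. Suppose that $d_W(a,b)\leq K$ for every essential subsurface $W\subseteq Z$ of positive complexity that contains $p$. Then the distance from $a$ to $b$ in $\arc(Z,p)$ is at most $(C(K+\zeta))^\zeta$.
\end{lemma}

\begin{proof}
Let $F(\zeta,K)$ be the supremum of this distance over all cases of complexity at most $\zeta$. For a pair of pants, $\arc(Z,p)$ has diameter $1$. If $\zeta=1$, each arc misses exactly one curve, and each curve misses some arc at $p$. Arcs that miss equal or adjacent curves intersect a bounded number of times. So $F(1,K)\leq CK$.

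Suppose that $\zeta\geq2$. If $Z'\subset Z$ is a subsurface containing $p$, we convert an arc of $\arc(Z',p)$ to an arc of $\arc(Z,p)$ as follows. If it ends at a puncture of $Z$, we leave it alone. If it ends on a boundary curve of $Z'$, we follow it from $p$, go once around that curve, and return. Disjoint arcs are converted to arcs that meet at most four times, so conversion is $5$--Lipschitz.

Choose a tight geodesic $v_0,\ldots,v_k$ in $Z$, with $v_0$ disjoint from $a$ and $v_k$ disjoint from $b$. Then $k\leq K+C$. Let $Z_j$ be the component of $Z-v_j$ containing $p$, and let $Z_j'$ be the component of $Z-(v_j\cup v_{j+1})$ containing $p$. For $0\leq j<k$, take the initial segment of $b$ in $Z_j'$, starting from $p$, and convert it to an arc $a_j$ of $Z$. Put $a_{-1}=a$ and $a_k=b$. Then $a_{j-1}$ and $a_j$ both lie in $\arc(Z_j,p)$.

Let $W\subseteq Z_j$ have positive complexity and contain $p$. We claim that $d_W(a_j,b)\leq C$. This is clear for $j=k$. If $j<k$ and $v_{j+1}$ misses $W$, then $W\subseteq Z_j'$, and the claim follows from the definition of $a_j$. If $v_{j+1}$ cuts $W$, then so do $v_{j+1},\ldots,v_k$, because $v_j$ misses $W$. So $d_W(v_{j+1},v_k)\leq C$. As $a_j$ is disjoint from $v_{j+1}$ and $b$ is disjoint from $v_k$, the claim follows.

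The same argument applies to $a_{j-1}$ when $j>0$. If $v_{j-1}$ misses $W$, then $d_W(a_{j-1},b)\leq C$. Otherwise $v_0,\ldots,v_{j-1}$ all cut $W$, and $d_W(a_{j-1},a)\leq C$. In every case,
\[
d_W(a_{j-1},a_j)\leq K+C.
\]
Thus $a_{j-1}$ and $a_j$ lie within distance $F(\zeta-1,K+C)$ in $\arc(Z_j,p)$. Converting these paths and concatenating them, we obtain
\[
F(\zeta,K)\leq5(K+C)\,F(\zeta-1,K+C).
\]
The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:projections}]
Let $Z\subseteq Y$ be a subsurface of positive complexity containing $p_i$. Every arc of $\arc(Y,p_i)$ cuts $Z$, and disjoint arcs have nearby projections. So $d_Z(\nu^-,\nu^+)\leq Ch\leq CQ(\gamma)$. For the annulus about $\gamma$, we have $t\leq h+t^2/h=Q(\gamma)$. Thus $K\leq CQ(\gamma)$, and the upper bound follows from Corollary~\ref{cor:systole}.

Each component of $Y$ has complexity at most $3g-4$. Apply Lemma~\ref{lem:arc-bound} to an arc of $\pi_i(\nu^-)$ and an arc of $\pi_i(\nu^+)$, with $K+C$ in place of $K$. Since $t\leq K$ and $3g-4\geq2$, this gives
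\[
Q(\gamma)\leq h+t^2\leq\big(C(K+g)\big)^{3g-4}.
\]
Now apply the lower bounds of Corollary~\ref{cor:systole}. The factor $Cg^{21}$ is absorbed by increasing the constant inside the power.
\end{proof}

\end{document}
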